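\documentclass[a4paper,12pt]{scrartcl}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\O}{{\mathcal{O}}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\comp}{\mathrm{comp}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
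\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Almost linear energy scaling in compliance minimization for multiple loads and attainment of the Hashin--Shtrikman bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the minimization of compliance plus volume plus $\varepsilon$ times perimeter for an elastic body that has to carry finitely many uniform loads, in any dimension and for any Poisson ratio.
For a single uniaxial or shear load the perimeter term is known to raise the cost by $\varepsilon^{2/3}$ or $\varepsilon^{1/2}$, and the optimal laminates have rank one or two.
Several loads can require laminates of rank six in three dimensions, so one might expect a much larger excess cost.
We show that the opposite is true.
Under a nondegeneracy condition, which holds for every isotropic family of loads, the excess cost is $\varepsilon^{1-o(1)}$, and the unpenalized problem has a minimizer whose characteristic function lies in $W^{s,1}$ for all $s<1$.
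The condition is sharp: without it the excess cost is at least of order $\varepsilon^{8/9}$, and there is no minimizer.
It follows that at every volume fraction one periodic set attains both the bulk and the shear bound of Hashin and Shtrikman, and that bodies with finitely many cubical cavities per period approach these bounds faster than any power of their surface area.
The main step is a quantitative convex integration scheme for a differential inclusion of fourth order.
\end{abstract}

\section{Introduction}

This article asks how much surface area an elastic structure needs in order to carry several loads almost optimally.
We use the cost functional of Kohn and Wirth \cite{KoWi14,KoWi16} and of Potthoff and Wirth \cite{PoWi22}, the sum of compliance, volume and a small multiple of the perimeter.
Each of these works treats one particular load and finds that a branched version of the optimal laminate has the best energy scaling.
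We allow an arbitrary finite family of uniform loads and identify exactly those families for which the excess cost is almost linear in the perimeter weight.
Most of the work lies in the construction for the upper bound.

\subsection{Motivation}

Bones and most engineering structures have to withstand more than one load.
Without a perimeter term the corresponding design problem is well understood: the least sum of compliances at given volume is reached by sequential laminates \cite{Av87,Al02}.
The central example is an isotropic family of loads, for which the optimum is given by the Hashin--Shtrikman bounds on the bulk and the shear modulus \cite{HaSh63}.
Francfort and Murat \cite{FrMu86} showed that laminates reach both bounds simultaneously.
This takes three lamination directions in the plane and six in space (see also \cite{FrMuTa95}), each on its own length scale.
The bounds are reached in the limit where all ratios between these scales become infinite.

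It is natural to ask whether so much complexity is needed.
For the bulk modulus alone it is not, as the structures of Vigdergauz and their higher-dimensional analogues show \cite{GrKo95,LiJaLe21}.
For a single planar shear load, on the other hand, there is an obstruction to optimal periodic microstructures \cite{AlAu99}.
Arrays of crossing plates reach both bounds to leading order as the volume fraction tends to zero \cite{BoKo08,BeWaMc17}.
At fixed volume fraction, single-scale designs have been studied numerically and come close to the bounds \cite{TrSiGr19}.
To our knowledge, no periodic set was known to attain both bounds, and it was not known how fast the gap can close as the surface area grows.

Energy scaling laws make the question quantitative.
If $\varepsilon$ is the weight of the perimeter, the excess cost is of order $\varepsilon^{2/3}$ for a uniaxial load \cite{KoWi14,PoWi22} and of order $\varepsilon^{1/2}$ for a planar shear load \cite{KoWi16}.
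These are the cases $k=1,2$ of the law $\varepsilon^{2/(k+2)}$, which R\"uland and Tribuzio established for model problems with laminates of rank $k$ \cite{RuTr23}; see \cite{MaRu25} for variants in linearized elasticity.
For isotropic loads in three dimensions this pattern suggests $\varepsilon^{1/4}$.
We prove that the correct exponent is $1$.

Our construction belongs to the method of convex integration \cite{MuSv99}.
R\"uland, Zillinger and Zwicknagl \cite{RuZiZw18} showed for models of shape-memory alloys that this method can give solutions with some fractional Sobolev regularity.
The link between such regularity and scaling laws is due to R\"uland, Taylor and Zillinger \cite{RuTaZi19}.
Here we need every order of differentiability below one.

\subsection{Problem formulation and main result}

Let $\Omega\subset\R^d$, $d\geq2$, be a bounded connected Lipschitz domain, for instance the box of \cite{PoWi22}.
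A design is a measurable set $\O\subset\Omega$ filled with an isotropic material,
\[
\CC e=2\mu e+\lambda(\tr e)\Id,\qquad \mu>0,\quad d\lambda+2\mu>0,
\]
and $\Omega\setminus\O$ is void.
We are given a tuple $\hat\sigma=(\hat\sigma_1,\dots,\hat\sigma_m)$ of symmetric matrices.
In the $j$th load case, $\partial\Omega$ is subject to the traction of the constant stress $\hat\sigma_j$.
With $\comp(\O)$ denoting the sum of the $m$ compliances, the cost is
\[
\J^\varepsilon(\O)=\comp(\O)+\vol(\O)+\varepsilon\,\per_\Omega(\O).
\]
Positive weights in front of the compliances and the volume can be absorbed into $\hat\sigma$ and $\varepsilon$.
Tensors act on tuples componentwise, and we write $\sigma:\tau=\sum_j\tr(\sigma_j\tau_j)$ and $\|\sigma\|^2=\CC^{-1}\sigma:\sigma$.

The results are expressed through the stress in a thin plate with unit normal $\nu$ under the strain $e$,
\begin{equation}\label{eq:plate}
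P(\nu)e=2\mu\,\Pi e\Pi+\lambda^*\tr(\Pi e)\,\Pi,\qquad
\Pi=\Id-\nu\otimes\nu,\qquad\lambda^*=\frac{2\lambda\mu}{\lambda+2\mu}.
\end{equation}
The optimal volume fraction is
\begin{equation}\label{eq:theta}
\theta=\max\{\hat\sigma:e\mid P(\nu)e:e\leq1\text{ for all }\nu\in S^{d-1}\},
\end{equation}
where $e$ runs over $m$-tuples of symmetric matrices.
We assume $0<\theta<1$.
For $\theta=0$ there is no load, and for $\theta\geq1$ the full block $\O=\Omega$ is optimal (see Section~\ref{sec:linear}).
We call $\hat\sigma$ \emph{nondegenerate} if there are a tuple $e$ and a continuous function $f>0$ on $S^{d-1}$ with
\begin{equation}\label{eq:nondeg}
\hat\sigma=\int_{S^{d-1}}f(\nu)P(\nu)e\d\nu
\qquad\text{and}\qquad
P(\nu)e:e=1\quad\text{for all }\nu\in S^{d-1},
\end{equation}
and \emph{degenerate} otherwise.
Mechanically, \eqref{eq:nondeg} says that an optimal laminate may use layers of every orientation.
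Every isotropic family of loads is nondegenerate, and nondegeneracy is an open condition among families that span the symmetric matrices (Proposition~\ref{prop:examples}).

\begin{theorem}[Energy scaling for multiple loads]\label{thm:main}
Let $0<\theta<1$. The infimum of $\J^0$ is
\begin{equation}\label{eq:Jstar}
\J_0^*=|\Omega|\left(\|\hat\sigma\|^2+2\theta-\theta^2\right),
\end{equation}
and the following alternative holds, with positive constants independent of $\varepsilon\in(0,1)$.
\begin{enumerate}
\item[(i)] If $\hat\sigma$ is nondegenerate, then
\[
c\,\varepsilon\leq\inf_{\O\subset\Omega}\J^\varepsilon(\O)-\J_0^*\leq C_s\,\varepsilon^s\qquad\text{for every }s\in(0,1).
\]
The upper bound is achieved by removing finitely many disjoint closed cubes from $\Omega$.
Moreover, $\J^0$ has a minimizer $\O$ with $\chi_\O\in W^{s,1}(\R^d)$ for all $s\in(0,1)$.
\item[(ii)] If $\hat\sigma$ is degenerate, then
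\[
\inf_{\O\subset\Omega}\J^\varepsilon(\O)-\J_0^*\geq c\,\varepsilon^{8/9},
\]
and $\J^0$ has no minimizer among measurable sets.
\end{enumerate}
The same bounds hold with $\per_{\R^d}$ in place of $\per_\Omega$.
\end{theorem}

The value \eqref{eq:Jstar} is classical \cite{Al02}; the new assertions are (i) and (ii).

To state the periodic counterpart, let $Q=(0,1)^d$.
The effective tensor $\CC^*(\O)$ of $\O\subset Q$ is defined by letting $\CC^*(\O)^{-1}\bar\sigma:\bar\sigma$ be the least value of $\int_Q\|\sigma\|^2$ among periodic divergence-free stresses with mean $\bar\sigma$ that vanish outside $\O$.

\begin{theorem}[Attainment of the Hashin--Shtrikman bounds]\label{thm:HS}
Let $f>0$ be continuous on $S^{d-1}$ with $\theta=\int f<1$, and define $\CC_f$ by
\begin{equation}\label{eq:Cf}
\CC_f^{-1}=\CC^{-1}+(1-\theta)\Big(\int_{S^{d-1}}f(\nu)P(\nu)\d\nu\Big)^{-1}.
\end{equation}
\begin{enumerate}
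\item[(i)] There is a set $\O\subset Q$, independent of $\lambda$ and $\mu$, such that $\vol(\O)=\theta$, $\CC^*(\O)=\CC_f$, and $\chi_\O\in W^{s,1}(\R^d)$ for all $s\in(0,1)$.
\item[(ii)] For every $k\geq1$ and all sufficiently large $p$ there is a set $\O'\subset Q$, obtained by removing finitely many disjoint closed cubes, with
\[
\per_Q(\O')\leq p,\qquad|\vol(\O')-\theta|\leq p^{-k},\qquad\CC^*(\O')\geq(1-p^{-k})\,\CC_f.
\]
\end{enumerate}
\end{theorem}

Equation \eqref{eq:Cf} is the formula for sequential laminates of solid and void \cite{Al02}.
For constant $f$ it gives the isotropic tensor whose two moduli equal the Hashin--Shtrikman upper bounds.
In three dimensions, with $\kappa=\lambda+\frac23\mu$, these are
\[
\kappa^*=\frac{4\theta\kappa\mu}{4\mu+3(1-\theta)\kappa},\qquad
\mu^*=\frac{\theta\mu(9\kappa+8\mu)}{9\kappa+8\mu+6(1-\theta)(\kappa+2\mu)}.
\]

We now outline the construction.
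At each stage the domain consists of a finished solid part and of cubical cells, each filled with a homogeneous composite that remains to be resolved.
A cell of side $r$ and material density about $\beta$ is given the weight $r^{d-s}\beta^\gamma$, where $s<1$ is close to $1$ and $\gamma>0$ is small.
The aim is to resolve a cell into new cells of at most half its weight in total.

\paragraph{Reduction to low density.}
We first insert thin solid lenses until the remaining composite is very light.
This multiplies the total weight by a large but finite constant.
From then on the high rank of the original laminate plays no role.

\paragraph{Bands.}
In a light cell we move almost all material into thin bands of finitely many orientations, as in the plate arrays of \cite{BoKo08}.
All orientations use the same spacing.
Between the bands the density decays exponentially away from the cell boundary, so that only a thin boundary layer contributes to the weight.

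\paragraph{Crossings.}
The bands cannot simply be made solid, since the material would overlap where they cross.
We resolve them into lenses instead, which become finer towards the crossings.
For a band of relative width $w$ this leaves cells of total weight $O(w^{1-s})$, which is small because $s<1$.

\paragraph{Return to homogeneous cells.}
These operations leave a composite that varies within each cell.
A spline approximation makes it exactly piecewise constant again, at the price of a bounded factor in the weight.

\begin{remark}[Scope]
Theorem~\ref{thm:main}(i) determines the scaling exponent but leaves room for a factor that grows more slowly than any power of $1/\varepsilon$.
We do not know whether $\J^0$ has a minimizer of finite perimeter in general.
The exponent $\frac89$ only serves to separate the two cases and is not claimed to be optimal.
The dependence of the constants on $s$ and $\theta$ is not tracked.
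The exact minimizers are countable unions of lenses, and their compliance is understood in the stress formulation, as for Borel sets in \cite{PoWi22}.
The designs for $\varepsilon>0$ are connected Lipschitz bodies.
\end{remark}

\section{Model description and relation to a differential inclusion}

Here we define the cost, discuss the nondegeneracy condition, and reduce all upper bounds to one statement about a scalar potential.

\subsection{Cost components}

A tuple $\sigma$ of symmetric matrix fields in $L^2(\Omega)$ is \emph{admissible} for $\O$ if $\sigma=0$ almost everywhere in $\Omega\setminus\O$ and if
\[
\tilde\sigma=(\sigma-\hat\sigma)\chi_\Omega
\]
is divergence-free in $\R^d$.
The second condition combines equilibrium in $\Omega$ with the traction condition on $\partial\Omega$.
We set
\[
\comp(\O)=\inf\Big\{\int_\Omega\|\sigma\|^2\d x\;\Big|\;\sigma\text{ admissible for }\O\Big\}\in[0,\infty].
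\]
The volume $\vol(\O)=|\O|$ is the Lebesgue measure, and $\per_V(\O)$ is the total variation of $\chi_\O$ in the open set $V$.
For $\varepsilon=0$ the perimeter term is omitted.
A compactly supported divergence-free field has integral zero.
Hence every admissible $\sigma$ satisfies
\begin{equation}\label{eq:means}
\int\tilde\sigma=0,\qquad
\int_\Omega\|\sigma\|^2=|\Omega|\,\|\hat\sigma\|^2+\int\|\tilde\sigma\|^2,\qquad
\int_\O\tilde\sigma=(|\Omega|-|\O|)\,\hat\sigma.
\end{equation}

\subsection{Plates and fourth moments}

A direct calculation from \eqref{eq:plate} gives
\begin{equation}\label{eq:proj}
(P(\nu)e)\nu=0,\qquad
\CC^{-1}P(\nu)e:\tau=e:\tau\quad\text{for all symmetric $\tau$ with }\tau\nu=0.
\end{equation}
In particular $P(\nu)$ is symmetric, and $P(\nu)e:e=\|P(\nu)e\|^2$.
If $P(\nu)e=0$ for all $\nu$, then \eqref{eq:proj} with $\tau$ of rank one gives $e=0$.
Thus $\int fP$ is positive definite for $f>0$, and the maximum in \eqref{eq:theta} is taken over a compact set.

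Let $\Sy$ be the space of fully symmetric fourth order tensors on $\R^d$ with the Frobenius norm.
We write $\nu^4=\nu\otimes\nu\otimes\nu\otimes\nu$ and $\tr A=\sum_{i,j}A_{iijj}$, so that $\tr D^4u=\Delta^2u$ and $|\tr A|\leq d|A|$.
The tensors $\nu^4$ span $\Sy$.
Therefore the convex cone
\[
\cone=\Big\{\int_{S^{d-1}}f(\nu)\,\nu^4\d\nu\;\Big|\;f>0\text{ continuous}\Big\}
\]
is open.
Its closure $\overline\cone$ consists of the nonnegative combinations of the $\nu^4$, and $|A|\leq\tr A$ on $\overline\cone$.
A homogeneous quartic polynomial $q$ defines a linear map $A\mapsto q[A]$ on $\Sy$ through $q[\nu^4]=q(\nu)$.
Replacing $\Pi$ by $|\xi|^2\Id-\xi\otimes\xi$ in \eqref{eq:plate} turns $P$ into such a polynomial $P(\xi)$, so $P[A]$ is defined.

Let $e$ be a maximizer in \eqref{eq:theta}.
The constraints are convex and hold strictly at $0$.
By the Lagrange multiplier rule, $\hat\sigma$ is a nonnegative combination of tuples $P(\nu)e$ with $P(\nu)e:e=1$.
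Thus there is $A\in\overline\cone$ with
\begin{equation}\label{eq:KKT}
\hat\sigma=P[A]e,\qquad\tr A=\hat\sigma:e=\theta.
\end{equation}
If \eqref{eq:nondeg} holds, the Cauchy--Schwarz inequality shows that the tuple $e$ from \eqref{eq:nondeg} is a maximizer.
In that case \eqref{eq:KKT} holds with $A\in\cone$.

\begin{proposition}[Examples of nondegenerate loads]\label{prop:examples}
If $\hat\sigma\neq0$ is isotropic, meaning that the quadratic form $e\mapsto\sum_j(\hat\sigma_j:e)^2$ is invariant under rotations, then $\hat\sigma$ is nondegenerate.
The nondegenerate tuples whose entries span the symmetric matrices form an open set.
\end{proposition}

\begin{proof}
In the isotropic case take a constant $f$ and $e=(\int fP)^{-1}\hat\sigma$.
Then $P(\nu)e:e$ is a positive constant, which equals $1$ for a suitable value of $f$.

In general, consider $g(A)=P[A]^{-1}\hat\sigma:\hat\sigma+\tr A$ on $\cone$ and put $e=P[A]^{-1}\hat\sigma$. Then
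\[
Dg(A)B=\tr B-P[B]e:e,\qquad D^2g(A)(B,B)=2P[A]^{-1}P[B]e:P[B]e.
\]
So $\hat\sigma$ is nondegenerate exactly if $g$ has a critical point.
If the $\hat\sigma_j$ span, then so do the $e_j$, and the second derivative is positive unless $P[B]=0$.
The implicit function theorem gives the claim once we know that $P[B]=0$ implies $B=0$.
Now $P(\xi)\Id$ is a positive multiple of $|\xi|^2(|\xi|^2\Id-\xi\otimes\xi)$.
Hence $P[B]=0$ implies $q[B]=0$ for all quartics $q$ divisible by $|\xi|^2$.
Modulo these, $P(\xi)e':e'=(2\mu+\lambda^*)(e'\xi\cdot\xi)^2$ for every symmetric matrix $e'$, and $2\mu+\lambda^*>0$.
Since squares of quadratic forms span all quartics, $B=0$.
\end{proof}

\subsection{A differential inclusion of fourth order}

For a bounded open set $V$ let $X(V)$ be the space of all $u\in W^{4,\infty}(\R^d)$ that vanish outside $V$.
Their derivatives up to order four vanish almost everywhere outside $V$.
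Given $A\in\overline\cone$, we look for $\O\subset\Omega$ and $u\in X(\Omega)$ with
\begin{equation}\label{eq:inclusion}
A+D^4u=0\quad\text{a.e.\ in }\Omega\setminus\O,\qquad\tr(A+D^4u)=1\quad\text{a.e.\ in }\O.
\end{equation}
Then $u$ is the biharmonic potential of $\chi_\O-(\tr A)\chi_\Omega$, and \eqref{eq:inclusion} asks the void to have the uniformity property that Eshelby found for a single ellipsoid \cite{Es57}.
The second order analogue of \eqref{eq:inclusion} describes the E-inclusions of \cite{LiJaLe21}, which are obtained there from an obstacle problem.

We call $(\O,u)$ an \emph{$\eta$-solution} if the first condition in \eqref{eq:inclusion} holds, the second holds outside a set of measure at most $\eta$, and $|A+D^4u|\leq K$.
Here $K$ is a constant depending only on $d$, fixed by the construction in Section~\ref{sec:upper}.

\begin{theorem}[Solutions of the inclusion]\label{thm:inclusion}
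Let $A\in\overline\cone$ with $\tr A<1$.
\begin{enumerate}
\item[(i)] There is an $\eta$-solution for every $\eta>0$.
\item[(ii)] If $A\in\cone$, there are a $0$-solution $(\O,u)$ and, for all small $\varepsilon>0$, $\eta_\varepsilon$-solutions $(\O_\varepsilon,u_\varepsilon)$ such that $\Omega\setminus\O_\varepsilon$ is a finite union of disjoint closed cubes and
\begin{equation}\label{eq:rate}
\eta_\varepsilon+|\O_\varepsilon\triangle\O|+\varepsilon\,\per_{\R^d}(\O_\varepsilon)\leq C_s\,\varepsilon^s\qquad\text{for all }s\in(0,1).
\end{equation}
\end{enumerate}
\end{theorem}

Taking $\varepsilon=|h|$ in \eqref{eq:rate} gives $\|\chi_\O(\cdot+h)-\chi_\O\|_{L^1}\leq2C_s|h|^s$ for small $h\in\R^d$.
Hence $\chi_\O\in W^{s,1}(\R^d)$ for all $s\in(0,1)$.

\subsection{The relation between both problems}

We write $\F$ for the unitary Fourier transform, $\xi$ for the frequency, and $\nu=\xi/|\xi|$.

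\begin{lemma}[Stresses from potentials]\label{lem:potential}
Let $(\O,u)$ be an $\eta$-solution for $A$, let $\theta=\tr A$, and let $e$ be any tuple.
Then $\sigma=P[A+D^4u]e$ is admissible for $\O$ and the load $\hat\sigma=P[A]e$, and
\[
|\O|=\theta|\Omega|+O(\eta),\qquad
\int_\Omega\|\sigma\|^2=|\Omega|\left(\|\hat\sigma\|^2+(1-\theta)\,\hat\sigma:e\right)+O(\eta|e|^2).
\]
\end{lemma}

\begin{proof}
The field $\sigma$ vanishes in $\Omega\setminus\O$, and $\tilde\sigma=P[D^4u]e$ has the Fourier transform $\F(\Delta^2u)P(\nu)e$.
By \eqref{eq:proj} it is divergence-free, and
\[
\int\|\tilde\sigma\|^2=\int\Delta^2u\;\tilde\sigma:e.
\]
In $\Omega$ we have $\Delta^2u=\chi_\O-\theta$ up to an error $O(\eta)$ in $L^1$, and $|\tilde\sigma|\leq C|e|$.
The claims now follow from $\int\Delta^2u=0$ and \eqref{eq:means}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
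Take $A$ and $e$ from \eqref{eq:KKT}.
By Lemma~\ref{lem:potential}, every $\eta$-solution satisfies $\J^0(\O)\leq\J_0^*+C\eta$.
Theorem~\ref{thm:inclusion}(i) thus gives $\inf\J^0\leq\J_0^*$; the reverse inequality is proved in Section~\ref{sec:lower}.
For nondegenerate loads we may take $A\in\cone$.
Then Theorem~\ref{thm:inclusion}(ii) gives $\J^0(\O)\leq\J_0^*$ and $\J^\varepsilon(\O_\varepsilon)\leq\J_0^*+C_s\varepsilon^s$, with either perimeter.
For $\varepsilon$ bounded away from zero one can use the design $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HS}]
Apply Theorem~\ref{thm:inclusion}(ii) with $\Omega=Q$ and $A=\int f(\nu)\nu^4\d\nu$.
For a given mean stress $\bar\sigma$ let $e=P[A]^{-1}\bar\sigma$.
The stress $\sigma$ of Lemma~\ref{lem:potential} extends to a periodic divergence-free field with mean $\bar\sigma$ and energy $(1+O(\eta))\,\CC_f^{-1}\bar\sigma:\bar\sigma$.

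For the $0$-solution this field is the minimizer.
Indeed, let $\tau$ be periodic and divergence-free with mean zero and $\tau=0$ outside $\O$.
Fourier series and \eqref{eq:proj} give
\[
\int_Q\CC^{-1}\sigma:\tau=\int_Q\Delta^2u\;e:\tau=\int_Q(\chi_\O-\theta)\,e:\tau=0.
\]
This proves (i).
For (ii) use $\O_\varepsilon$ with $\varepsilon=p^{-2k}$ and $s=1-\frac1{4k}$.
Its perimeter is $O(p^{1/2})$, and $\eta_\varepsilon=O(p^{1/2-2k})$.
\end{proof}

\begin{remark}[Two elastic phases]
For a symmetric matrix $\tau$ let $\mathbb G(\xi)\tau=\CC^{-1}(|\xi|^4\tau-P(\xi)\CC^{-1}\tau)$, and let $(\O,u)$ be the $0$-solution in $Q$.
By \eqref{eq:proj}, $\epsilon=\bar\epsilon+\mathbb G[D^4u]\tau$ is a compatible periodic strain.
It is constant outside $\O$, and $\CC\epsilon+(1-\chi_\O)\tau$ is divergence-free.
So if the void is filled with a second material, the constant polarization used by Hashin and Shtrikman as a trial field is exact.
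For constant $f$ the set $\O$ therefore also attains both of their bounds for two well-ordered isotropic phases: the upper bounds if $\O$ contains the stiffer phase, and the lower bounds otherwise.
\end{remark}

\section{Lower bounds}\label{sec:lower}

All lower bounds come from one identity, a form of the Hashin--Shtrikman argument in which the remainder is kept (compare \cite{Ko91,Al02}).
Let $e$ be a maximizer in \eqref{eq:theta}, let $\sigma$ be admissible for $\O$, and set
\[
\E=\int_\Omega\|\sigma\|^2+|\O|-\J_0^*,\qquad v=\frac{|\O|}{|\Omega|},
\]
with $\J_0^*$ given by \eqref{eq:Jstar}.

\begin{lemma}[Excess cost identity]\label{lem:identity}
For $t\in\R$ and $\chi_t=\chi_\O-t\chi_\Omega$ we have
\begin{multline}\label{eq:identity}
\E+|\Omega|\left((t-v)^2-(\theta-v)^2\right)\\
=\int_{\R^d}\|\F\tilde\sigma-\F\chi_t\,P(\nu)e\|^2+\big(1-P(\nu)e:e\big)|\F\chi_t|^2\d\xi.
\end{multline}
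\end{lemma}

\begin{proof}
We have $(\F\tilde\sigma)\nu=0$.
By \eqref{eq:proj} and Plancherel's theorem the right-hand side equals $\int\|\tilde\sigma\|^2-2\chi_t\,\tilde\sigma:e+\chi_t^2\d x$.
By \eqref{eq:means} and $\hat\sigma:e=\theta$ this is
\[
\int_\Omega\|\sigma\|^2+|\Omega|\left(-\|\hat\sigma\|^2-2(1-v)\theta+v-2tv+t^2\right),
\]
which is the left-hand side.
\end{proof}

\subsection{Lower bound for arbitrary loads}\label{sec:linear}

The choice $t=v$ in \eqref{eq:identity} gives
\[
\E\geq|\Omega|(\theta-v)^2.
\]
In particular $\J^0\geq\J_0^*$.
Equality holds in the displayed inequality for $\O=\Omega$ and $\sigma=\hat\sigma$, so the full block is optimal when $\theta\geq1$.
Now let $0<\theta<1$.
If $|v-\theta|\geq\frac12\min\{\theta,1-\theta\}$, then $\E\geq c$.
Otherwise the relative isoperimetric inequality gives $\per_\Omega(\O)\geq c$.
In both cases $\J^\varepsilon(\O)-\J_0^*\geq c\varepsilon$.

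\subsection{Lower bound for degenerate loads}

Write $\chi=\chi_\O-\theta\chi_\Omega$, and note that $\|\chi\|_{L^2}$ is bounded above and below independently of $\O$.
We first show that a small excess cost forces $\F\chi$ to concentrate near an algebraic cone.

\begin{lemma}[Concentration of frequencies]\label{lem:concentration}
If $\hat\sigma$ is degenerate, there is a homogeneous quartic polynomial $q\geq0$, $q\not\equiv0$, such that for all $\O$ and all admissible $\sigma$
\[
\int q(\nu)|\F\chi|^2\d\xi\leq C\big(\E+\E^{1/2}\big).
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:identity} with $t=\theta$.
If $P(\nu)e:e$ is not identically $1$, take $q(\xi)=|\xi|^4-P(\xi)e:e$.

Otherwise consider the convex cone $\{P[B]e\mid B\in\cone\}$, which is open in its linear span.
By \eqref{eq:KKT} its closure contains $\hat\sigma$, and by degeneracy the cone itself does not.
So there is a tuple $\tau$ with $\tau:\hat\sigma=0$ and $\tau:P[B]e>0$ for all $B\in\cone$.
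Then $q(\xi)=\tau:P(\xi)e$ is nonnegative and nonzero.
By \eqref{eq:means} we have $\int\chi\,\tau:\tilde\sigma=0$, and therefore
\[
\int q(\nu)|\F\chi|^2\d\xi=\int\overline{\F\chi}\;\tau:\big(\F\chi\,P(\nu)e-\F\tilde\sigma\big)\d\xi\leq C\E^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Since $q>0$ almost everywhere and $\chi\neq0$, Lemma~\ref{lem:concentration} rules out $\J^0(\O)=\J_0^*$.

Now let $p=\per_\Omega(\O)<\infty$.
Choose coordinates $\xi=(\xi_1,\xi')$ with $q(1,0)>0$.
For each $\xi'$ the polynomial $q(\cdot,\xi')$ has degree four and the same leading coefficient, so $\{\xi_1\mid q(\xi)\leq t\}$ has length at most $Ct^{1/4}$.
Since $\chi$ is supported in $\overline\Omega$, we also have $\sup_{\xi_1}|\F\chi|^2\leq C\int|\F\chi|^2\d\xi_1$.
Hence, for a fixed small $t>0$, the set $\{q\leq t\}$ carries at most a quarter of $\int|\F\chi|^2$.

Next, $\|\chi(\cdot+h)-\chi\|_{L^2}^2\leq C(1+p)|h|$.
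Averaging over $|h|\leq1/R$ gives $\int_{|\xi|>R}|\F\chi|^2\leq C(1+p)/R$.
If $R$ is a large multiple of $1+p$, the set $\{|\xi|>R\}$ carries at most another quarter.
On the remaining set $q(\nu)\geq tR^{-4}$.
Lemma~\ref{lem:concentration} now yields $\E\geq c(1+p)^{-8}$, and thus $\E+\varepsilon p\geq c\varepsilon^{8/9}$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

It remains to prove Theorem~\ref{thm:inclusion}.
In this section $s$ always lies in $(0,1)$.
Constants $c,C$ depend only on $d$ unless further dependences are indicated, as in $C_s$ or $C(s,\eta)$.

A \emph{state} on a bounded open set $V$ is a bounded field $T=D^4\psi$ with $\psi\in W^{4,\infty}_{\mathrm{loc}}(V)$.
A \emph{refinement} of $T$ consists of a function $u\in X(V)$, countably many disjoint open cubes $Q_j\subset V$ with sides $r_j$, and tensors $A_j\in\Sy$, such that $T+D^4u=A_j$ in $Q_j$ and
\begin{equation}\label{eq:solid}
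\tr(T+D^4u)=1,\qquad|T+D^4u|\leq2d+4
\end{equation}
almost everywhere in $V\setminus\bigcup_jQ_j$.
We call this last set the \emph{solid part}, the $Q_j$ the \emph{cells}, and $\sum_jr_j^{d-s}$ the \emph{$s$-content}.
All cubes are parallel to the axes.

The scaling $u\mapsto r^4u(\cdot/r)$ transfers a refinement from $Q=(0,1)^d$ to a cube of side $r$ and multiplies the $s$-content by $r^{d-s}$.
Cells can be refined in turn.
Countably many such modifications can be combined, because of the following consequence of weak compactness: if $u_k\in X(V)$ and the $D^4u_k$ are uniformly bounded and converge almost everywhere, then their limit is $D^4u$ for some $u\in X(V)$.

Up to a null set, $V$ is the disjoint union of its Whitney cubes $Q'$, which satisfy $\diam Q'\leq\dist(Q',\partial V)\leq4\diam Q'$.
Their $s$-content is at most $C\,\M_s(V)$, where
\[
\M_s(V)=\int_V\dist(x,\partial V)^{-s}\d x.
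\]
This integral is finite for Lipschitz domains.
If $\Sigma$ is a union of $k$ hyperplanes or graphs of $1$-Lipschitz functions, then for every ball $B_r$ of radius $r$
\begin{equation}\label{eq:graphs}
\int_{B_r}\dist(x,\Sigma)^{-s}\d x\leq C_s\,k\,r^{d-s}.
\end{equation}

\subsection{Piecewise constant states}

The first tool replaces an almost constant state by an exactly piecewise constant one of bounded content.

\begin{lemma}[Freezing]\label{lem:freeze}
Let $T$ be a state on $Q$ with $|T-A|\leq\eta$ for some $A\in\Sy$.
Then $T$ has a refinement whose solid part is a null set, with $|A_j-A|\leq C\eta$ and $s$-content at most $C_s$ for every $s$.
\end{lemma}

\begin{proof}
We may assume $A=0$.

\emph{Step 1: box splines.}
Let $\Xi=\{(1,i,\dots,i^{d-1})\mid i=1,\dots,d+4\}\subset\Z^d$.
Any $d$ of these vectors are linearly independent.
For $Y\subset\Xi$ let $\partial_Y=\prod_{v\in Y}\partial_v$.
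For $k\leq4$ the operators $\partial_Y$ with $\#Y=k$ span all derivatives of order $k$.
To see this, fix $\Xi'\subset\Xi$ with $d-1+k$ elements and consider $k$-element subsets $Y,Y'\subset\Xi'$.
The symbol of $\partial_{Y'}$ vanishes on the line orthogonal to $\Xi'\setminus Y$ exactly if $Y'\neq Y$.
So we have found $\binom{d-1+k}k$ independent operators, as required.
In particular,
\[
|B|_*=\max\{|B(v_1,v_2,v_3,v_4)|\mid v_1,\dots,v_4\in\Xi\text{ distinct}\}
\]
is a norm on $\Sy$.

For $Y\subset\Xi$ with $\#Y\geq d$, the box spline $\mathcal B_Y$ is the density of the image of Lebesgue measure on $[0,1]^Y$ under $t\mapsto\sum_vt_vv$.
We use the following standard facts \cite[Ch.~I]{BoHoRi93}.
The function $\mathcal B_Y$ is bounded, nonnegative and compactly supported, and $\sum_{z\in\Z^d}\mathcal B_Y(\cdot-z)=1$.
If $\#Y>d$ and $v\in Y$, then
\[
\partial_v\mathcal B_Y=\mathcal B_{Y\setminus\{v\}}-\mathcal B_{Y\setminus\{v\}}(\cdot-v).
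\]
Finally, $\mathcal B_\Xi$ is locally a polynomial of degree at most four outside the mesh, which consists of the integer translates of the hyperplanes spanned by vectors of $\Xi$.

\emph{Step 2: one round.}
Let $T=D^4\psi$ with $|T|_*\leq\eta'$.
After subtracting a cubic polynomial, $\|\psi\|_{W^{4,\infty}(Q)}\leq C\eta'$.
Let $h\leq h_0$, where $h_0$ is small depending on $d$, let $\ell=h^5$, and define on $(\frac h2,1-\frac h2)^d$
\[
S(x)=\sum_{z\in\Z^d}\psi(\ell z)\,\mathcal B_\Xi(x/\ell-z).
\]
For $\#Y\leq4$, summation by parts shows that $\partial_YS(x)$ is a convex combination of iterated difference quotients of $\psi$ along the vectors of $Y$.
These have step $\ell$ and are taken within distance $C\ell$ of $x$.
Hence
\[
|D^4S|_*\leq\eta',\qquad|D^k(S-\psi)|\leq C\eta'\ell\quad\text{for }k\leq3.
\]
Choose $\zeta\in C_c^\infty((\frac h2,1-\frac h2)^d;[0,1])$ with $\zeta=1$ on $[h,1-h]^d$ and $|D^k\zeta|\leq Ch^{-k}$ for $k\leq4$.
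For $u=\zeta(S-\psi)$ we obtain
\[
|T+D^4u|_*\leq\eta'+C\eta'\ell h^{-4}=(1+Ch)\eta'.
\]
On $(h,1-h)^d$ the new state is locally constant outside at most $C/\ell$ hyperplanes.
We declare the Whitney cubes of this open set to be finished cells.
By \eqref{eq:graphs} their $s$-content is at most $C_sh^{-5}$.
The Whitney cubes of the frame $Q\setminus[h,1-h]^d$ remain unfinished.
They have $s$-content at most $C_sh^{1-s}$ and volume at most $2dh$.

\emph{Step 3: iteration.}
In round $i=0,1,\dots$ we apply Step 2 with $h_i=2^{-i}h_0$ to all unfinished cubes.
The states stay bounded by $C\eta\prod_i(1+Ch_i)\leq C\eta$, and the unfinished volume tends to zero.
The total $s$-content is at most
\[
\sum_{i\geq0}C_sh_i^{-5}\prod_{k<i}\big(C_sh_k^{1-s}\big).
\]
This is finite, since the product decays faster than exponentially in $i$.
\end{proof}

\subsection{Lenses}

The second tool removes a small multiple of $n^4$ from a state by turning it into solid lenses with normal $n$.
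It is important that the lenses need not become finer towards hyperplanes parallel to them.

\begin{lemma}[Lenses]\label{lem:lens}
For $\theta_0<1$, $L\geq1$ and $\delta\in(0,1]$ there is $\beta_0>0$ with the following property.
Let $D\subset Q$ be open and $\rho=\dist(\cdot,\R^d\setminus D)$.
Let $y=x\cdot n-y_0$ with $|n|=1$, let $Z=\{0<y<w\}$ be a slab of width $w\geq\delta$, and let $W=D\cap Z$.
Suppose that
\[
T=B+\beta(F+a\,n^4),\qquad0<\beta\leq\beta_0,
\]
is a state on $W$.
Here $B$ is constant with $|B|\leq2$ and $\tr B\leq\theta_0$, while $F\in C^\infty(W;\Sy)$ and $0\leq a\in C^\infty(\R^d)$ are bounded by $L$ together with their derivatives up to order ten.
Put $a_*=\max\{1,\|a\|_{C^4}\}$.
Then there are $u\in X(W)$ and an open set $V\subset W$ such that \eqref{eq:solid} holds almost everywhere in $W\setminus V$, and
\begin{gather}
|T+D^4u-B-\beta F|\leq C\delta a_*\beta\quad\text{a.e.\ in }V,\label{eq:lenserror}\\
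\M_s(V)\leq C_s\,\delta^{-s}\int_W\rho^{-s}\d x\quad\text{for every }s.\label{eq:lenscontent}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: plates of zero thickness.}
Let $\ell_k=2^{-k}w$.
Let $\vartheta_k$ be the mollification at radius $\ell_k/(4\delta)$ of the characteristic function of $\{\delta\rho>\ell_k\}$.
As $\rho\leq\frac12$, we have $\vartheta_{-1}=0$.
The functions $\omega_k=\vartheta_k-\vartheta_{k-1}$, $k\geq0$, are nonnegative, sum to $1$ in $D$, and satisfy
\[
\supp\omega_k\subset\{\tfrac34\ell_k\leq\delta\rho\leq\tfrac52\ell_k\},\qquad|D^j\omega_k|\leq C(\delta/\ell_k)^j\quad(j\leq10).
\]
Only indices with $\ell_k\leq\delta$ occur.

Let $y_\pm=\frac12\pm\frac1{2\sqrt3}$ be the nodes of the two-point Gauss rule on $[0,1]$, and let $g$ be the $1$-periodic function with
\[
g(y)=\tfrac1{12}(y-y_-)_+^3+\tfrac1{12}(y-y_+)_+^3-\tfrac1{24}y^4\qquad\text{for }y\in[0,1].
\]
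The rule is exact for cubics, so $g(y)=-\frac1{24}(y-1)^4$ near $y=1$.
Thus $g$ and its first three derivatives vanish at the integers, and $g''''=-1$ away from the nodes.
Define
\[
U=\chi_Z\sum_{k\geq0}\omega_k\,a\,\ell_k^4\,g(y/\ell_k).
\]
The \emph{plates of order $k$} are the nonempty sets
\[
\Gamma=\supp\omega_k\cap\{y=\ell_k(i+y_\pm)\},\qquad0\leq i<2^k.
\]
Away from the plates, $U$ is smooth in $W$ and of class $W^{4,\infty}$ across $D\cap\partial Z$.
The product rule gives
\begin{equation}\label{eq:U}
|D^4U+a\,n^4|\leq C\delta a_*\qquad\text{in $W$ away from the plates.}
\end{equation}

For a plate $\Gamma$ of order $k$ let $N_\Gamma$ be its open neighbourhood of radius $\ell_k/20$.
These neighbourhoods lie in $W$ and are pairwise disjoint.
Indeed, by the position of the nodes, $\Gamma$ has distance more than $\ell_k/10$ from $\partial Z$ and from the other plates of orders $k$ and $k+1$.
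It has distance at least $\ell_k/8$ from $\partial D$ and from $\supp\omega_{k'}$ for $|k'-k|\geq2$.

\emph{Step 2: thickening.}
Fix a plate $\Gamma$ of order $k$.
We rescale so that $\ell_k=1$, which does not increase any derivative, and shift $y$ so that $\Gamma\subset\{y=0\}$.
In this step and the next, $C'$ may depend on $d,\theta_0,L$, and $\beta$ is small.
In $N_\Gamma$ we have
\[
U=U_-+\tfrac16\alpha\,y_+^3,\qquad\alpha=\tfrac12\omega_ka\geq0,
\]
where $U_-$ and $\alpha$ are smooth, with derivatives up to order ten bounded by $C'$.
Put
\[
T_-=T+\beta D^4U_-,\qquad b=1-\tr T_-,\qquad t=\beta\alpha/b.
\]
Then $\|T_--B\|_{C^6}\leq C'\beta$.
So $b\geq(1-\theta_0)/2$ and $\|t\|_{C^6}\leq\bar t$ for a number $\bar t=C'\beta$.

The \emph{lens} is $\Lambda=\{x\in N_\Gamma\mid0<y<t(x)\}$.
The function $y-t$ is strictly increasing in the direction $n$, and $t$ vanishes on $\{y=0\}\setminus\Gamma$.
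Hence $\Lambda$ is the region between $\{y=0\}$ and the graph of a $1$-Lipschitz function that vanishes outside $\Gamma$ and takes values in $[0,\bar t]$.
Let $\varphi\in C_c^\infty(N_\Gamma)$ equal $1$ within distance $\frac1{40}$ of $\Gamma$, with $\|\varphi\|_{C^4}\leq C$, and let
\[
H=\tfrac b{24}\left(y_+^4-(y-t)_+^4\right)-\tfrac\beta6\alpha\,y_+^3.
\]
Adding $\varphi H$ to $\beta U$ cancels the singular term, so that $\beta U+\varphi H\in W^{4,\infty}(N_\Gamma)$.
We have $H=0$ for $y\leq0$ and, since $bt=\beta\alpha$,
\[
H=\tfrac b{24}\left(-6t^2y^2+4t^3y-t^4\right)\qquad\text{for }y\geq t.
\]
Therefore $|D^4(\varphi H)|\leq C'\beta^2$ almost everywhere outside $\Lambda$.
Inside $\Lambda$ the new state is
\[
T_-+D^4\big(\tfrac1{24}by^4\big)=B+(1-\tr B)\,n^4+O(\beta).
\]
Its trace is $1+f$ with $f=\Delta^2(\frac1{24}by^4)-b$.

\emph{Step 3: correction of the trace.}
The function $f$ is defined on all of $N_\Gamma$, and each of its terms contains a derivative of $b$ and a factor $y$.
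So $|f|\leq C'\beta|y|$ and $|Df|\leq C'\beta$.
Let $v_1,v_0$ be the bounded solutions of
\[
\Delta v_1=-\varphi f,\qquad\Delta v_0=v_1\qquad\text{in }\{|y|<4\bar t\}
\]
with zero boundary values.
Comparison with quadratic functions of $y$ gives $|v_1|\leq C'\beta^4$ and $|v_0|\leq C'\beta^6$.
Interior Schauder estimates on balls of radius comparable to $\bar t$ then give $|D^jv_0|\leq C'\beta^{6-j}$ for $j\leq4$ and $|y|\leq2\bar t$.
Let $v=\varphi\,\varphi_0(y/\bar t)\,v_0$, where $\varphi_0\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$.
Then $v$ is supported in $N_\Gamma$, $|D^4v|\leq C'\beta^2$, and $\Delta^2v=-f$ in $\Lambda$.

We now undo the scaling and set
\[
u=\beta U+\sum_\Gamma(\varphi H+v),\qquad V=W\setminus\bigcup_\Gamma(\Gamma\cup\overline\Lambda).
\]
The sum and the union are locally finite in $D$, and $|D^ju|\leq C'\rho^{4-j}$ for $j\leq4$.
So $u\in X(W)$, and $V$ is open.
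For small $\beta_0$, \eqref{eq:solid} holds in the lenses.
If also $C'\beta_0\leq\delta$, then \eqref{eq:lenserror} follows from \eqref{eq:U}.

\emph{Step 4: content.}
Cover $W$ with bounded overlap by balls $B_r(x)$ with $x\in W$ and $r=\delta\rho(x)/10$.
The ball $B_{2r}(x)$ lies in $D$ and meets at most $C$ plates and lenses.
Inside it, $\partial V$ is therefore contained in at most $C$ hyperplanes and $1$-Lipschitz graphs.
By \eqref{eq:graphs} the ball $B_r(x)$ contributes at most $C_sr^{d-s}$ to $\M_s(V)$.
Since $r\leq w$, we have $|B_r(x)\cap W|\geq cr^d$, and so
\[
r^{d-s}\leq C\delta^{-s}\int_{B_r(x)\cap W}\rho^{-s}.
\]
Summing over the balls proves \eqref{eq:lenscontent}.
\end{proof}

Repeating this step removes any part of a constant state, with bounded content.

\begin{lemma}[Removal]\label{lem:removal}
Let $\theta_0<1$ and $\eta>0$, and let $A,B\in\overline\cone$ with $\tr(A+B)\leq\theta_0$.
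Then the constant state $A+B$ on $Q$ has a refinement with $|A_j-B|\leq\eta\tr A$ and $s$-content at most $C(s,\theta_0,\eta)$ for every $s$.
\end{lemma}

\begin{proof}
We may assume $\eta\leq(1-\theta_0)/(2d)$.
First consider a constant state $B'+\beta n^4$ with $|B'|\leq2$ and $\tr B'\leq(1+\theta_0)/2$.
Apply Lemma~\ref{lem:lens} with $D=Q$, a slab containing $Q$, $F=0$, $a=1$ and $\delta=c\eta$.
Then apply Lemma~\ref{lem:freeze} in each Whitney cube of $V$.
For $\beta\leq\beta_0(\theta_0,\eta)$ this gives a refinement with $|A_j-B'|\leq\eta\beta$ and $s$-content at most $C(s,\eta)$.

By Carath\'eodory's theorem, and after splitting terms, $A=\sum_{i=1}^k\beta_in_i^4$ with unit vectors $n_i$, with $0<\beta_i\leq\beta_0$ and $k\leq\lceil1/\beta_0\rceil\dim\Sy$.
We remove these terms one after the other, each time in all cells.
The accumulated error never exceeds $\eta\sum_i\beta_i=\eta\tr A$, so the conditions on $B'$ remain valid.
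The final $s$-content is at most $C(s,\eta)^k$.
\end{proof}

\subsection{The elementary cell}

Let $N=\dim\Sy$.
Fix unit vectors $n_1,\dots,n_N$, none parallel to a coordinate axis, such that the $n_i^4$ form a basis of $\Sy$.
No two of them are parallel.
By the \emph{coordinates} of a tensor we mean its coefficients in this basis.
We say that a tensor has \emph{density $\beta$} if all its coordinates lie in $[\beta,3\beta]$.
From now on, each cell we produce is labelled with one such number $\beta$.
Let $I=2\sum_in_i^4$.
Lemma~\ref{lem:removal} with $B=\beta I$ and $\eta=c/R$ has the following consequence.

\begin{itemize}
\item[(R)] A constant state on $Q$ with trace at most $\frac12$ and all coordinates in $[2\beta,R\beta]$ has a refinement whose cells have density $\beta$ and whose $s$-content is at most $C(s,R)$ for every $s$.
\end{itemize}

The next proposition is the core of the proof.

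\begin{proposition}[Halving the weight]\label{prop:cell}
For $s\in(0,1)$ and $\gamma\in(0,1)$ there is $\beta_*>0$ with the following property.
Every constant state on $Q$ of density $\beta\leq\beta_*$ has a refinement whose cells have densities $\beta_j\in[\beta^2,\beta/4]$ and satisfy
\begin{equation}\label{eq:halving}
\sum_jr_j^{d-s}\Big(\frac{\beta_j}\beta\Big)^\gamma\leq\frac12.
\end{equation}
For every $s'\in(0,1)$ its $s'$-content is at most $C(s,\gamma,s')$.
\end{proposition}

The proof takes up the rest of this subsection.
It uses small parameters, which are chosen in the order
\[
c_0,\qquad h,\qquad w_1>w_2>\dots>w_N,\qquad\beta_*.
\]
The first depends only on $d$.
We put $w_0=1$ and $\ell=c_0h$, and write the given state as $\beta\sum_ia_in_i^4$ with $a_i\in[1,3]$.

\paragraph{Concentration into bands.}
Fix a smooth function $z:\R\to[0,1)$ with $z(t)=0$ for $t\leq1$ and $z(t)=1-e^{-t}$ for $t\geq2$.
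Define
\[
\zeta(x)=\prod_{k=1}^dz\Big(\frac{x_k}h\Big)\,z\Big(\frac{1-x_k}h\Big),\qquad\phi=1-\zeta.
\]
The first four derivatives of $z$ are bounded by $C(1-z)$.
So in $Q$, for some $\phi_*>0$ depending on $h$,
\begin{equation}\label{eq:phi}
|D^k\zeta|\leq Ch^{-k}\phi\quad(1\leq k\leq4),\qquad\phi_*\leq\phi\leq Ce^{-\dist(x,\partial Q)/h}.
\end{equation}
In particular, $\phi$ changes by a factor of at most $1+Cc_0$ over distances up to $\ell$.

Let $p_i$ be the $1$-periodic function that equals $1/w_i$ on $(0,w_i)$ and $0$ on $[w_i,1]$.
Let $G_i$ be the $1$-periodic function with mean zero and $G_i''''=p_i-1$.
It is bounded in $C^3$ independently of $w_i$.
We add the potential $\beta\zeta\sum_ia_i\ell^4G_i(x\cdot n_i/\ell)\in X(Q)$.
Writing $p_i$ also for $p_i(x\cdot n_i/\ell)$, we obtain from \eqref{eq:phi} the state
\begin{equation}\label{eq:bands}
T=\beta\Big(\sum_{i=1}^Na_i(\phi+\zeta p_i)\,n_i^4+E\Big),\qquad|E|\leq Cc_0\phi.
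\end{equation}

The \emph{bands} of family $i$ are the slabs of width $w_i\ell$ on which $p_i>0$ and which meet $Q$.
There are at most $C/\ell$ of them, and we denote their union by $Z_i$.
Each overlap is assigned to the family with the thinnest bands.
That is, we set
\[
V_0=Q\setminus\bigcup_{i}\overline{Z_i},\qquad
D_i=Q\setminus\Big(\bigcup_{k<i}\partial Z_k\cup\bigcup_{k>i}\overline{Z_k}\Big),\qquad
W_i=D_i\cap Z_i.
\]
The open sets $V_0,W_1,\dots,W_N$ are disjoint and cover $Q$ up to a null set.

\paragraph{Resolution of the bands.}
In $W_i$ we have $T=\beta(F_i+E+a\,n_i^4)$ with
\[
a=\frac{a_i\zeta}{w_i},\qquad F_i=\phi\sum_{k=1}^Na_kn_k^4+\zeta\sum_{k<i}a_kp_kn_k^4.
\]
All $p_k$ are locally constant in $W_i$.
So $F_i+E$ is smooth there, with derivatives bounded in terms of $h,w_1,\dots,w_N$.
We apply Lemma~\ref{lem:lens} in each band of family $i$, with $B=0$, $D=D_i$ and $\delta=c_hw_i$.
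Since $a_*\leq Ch^{-4}/w_i$, we can choose $c_h\leq\ell$, depending only on $h$ and $d$, so that the error in \eqref{eq:lenserror} is at most $c_0\phi_*\beta$.
Let $V_i\subset W_i$ be the union of the resulting open sets, and let $T'$ be the resulting state on $Q$.
With $F_0=\phi\sum_ka_kn_k^4$ we then have
\begin{equation}\label{eq:afterbands}
|T'-\beta F_i|\leq Cc_0\,\beta\phi\qquad\text{a.e.\ in }V_i,\quad i=0,\dots,N,
\end{equation}
and $T'$ satisfies \eqref{eq:solid} almost everywhere outside these sets.

For $i\geq1$ the boundary of $D_i$ lies in at most $C/\ell$ hyperplanes.
Their angles with the bands of family $i$ are bounded below.
Slicing each band by hyperplanes normal to $n_i$, we find $\int_{W_i}\dist(x,\partial D_i)^{-s}\d x\leq C(s,h)\,w_i$.
Thus \eqref{eq:lenscontent} gives
\begin{equation}\label{eq:bandcontent}
\M_s(V_i)\leq C(s,h)\,w_i^{1-s},\qquad i=1,\dots,N.
\end{equation}

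\paragraph{Formation of the new cells.}
Let $Q'$ be a Whitney cube of $V_i$, $0\leq i\leq N$, with side $r$ and centre $x_0$.
Its diameter is at most $w_i\ell$, and all $p_k$ are constant on it.
By \eqref{eq:phi} we have $|DF_0|\leq C\phi/h$, and $|DF_i|\leq C\phi/(hw_{i-1})$ for $i\geq1$.
Together with \eqref{eq:afterbands} and $w_i\leq w_{i-1}$ this gives
\[
|T'-\beta F_i(x_0)|\leq Cc_0\,\beta\phi(x_0)\qquad\text{a.e.\ in }Q'.
\]
We apply Lemma~\ref{lem:freeze} in $Q'$.
The constant in the last estimate depends only on $d$.
So we can fix $c_0$ such that the coordinates of the resulting constant states differ from those of $\beta F_i(x_0)$ by at most $\frac12\beta\phi(x_0)$.
With
\[
\beta'=\tfrac14\beta\phi(x_0),
\]
these coordinates lie in $[2\beta',R_i\beta']$, where $R_0=14$ and $R_i=14/(\phi_*w_{i-1})$ for $i\geq1$.
Finally we apply (R) to each of these states.
The cube $Q'$ is thereby refined into cells of density $\beta'$ and $s$-content at most $C(s,R_i)\,r^{d-s}$.

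\paragraph{Weight of the new cells.}
The cells in $V_0$ contribute to the sum in \eqref{eq:halving} at most
\[
C_s\int_{V_0}\phi^\gamma\dist(x,\partial V_0)^{-s}\d x.
\]
In any ball of radius $2\ell$, the set $\partial V_0$ lies in at most $C$ hyperplanes, whatever the $w_i$ are.
Covering $Q$ by balls of radius $\ell$ and using \eqref{eq:graphs} and \eqref{eq:phi}, we bound the contribution by
\[
C_s\,\ell^{-s}\int_Q\phi^\gamma\d x\leq C(s,\gamma)\,h^{1-s}.
\]
We fix $h$ so that this is at most $\frac14$.

By \eqref{eq:bandcontent}, the cells in $V_i$, $i\geq1$, contribute at most
\[
C(s,R_i)\,\M_s(V_i)\leq C(s,h,w_{i-1})\,w_i^{1-s}.
\]
The constant does not depend on $w_i,\dots,w_N$.
We can therefore choose $w_1,\dots,w_N$ one after the other so that each contribution is at most $\frac1{4N}$.
This proves \eqref{eq:halving}.
The same estimates with $s'$ in place of $s$ bound the $s'$-content.

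Last, we choose $\beta_*\leq\phi_*/4$ so small that Lemma~\ref{lem:lens} applies in all bands and that the states to which (R) is applied have trace at most $\frac12$.
Then $\beta^2\leq\beta'\leq\beta/4$, and Proposition~\ref{prop:cell} is proved.\qed

\subsection{Full construction}

We now prove Theorem~\ref{thm:inclusion}, beginning with part (ii).
So let $A\in\cone$ with $\tr A<1$.
Constants may now also depend on $A$ and $\Omega$.

\paragraph{Generations of cells.}
For $i\geq2$ let $s_i=1-\frac1i$ and $\gamma_i=\frac1i$.
Choose a strictly decreasing null sequence $b_2,b_3,\dots$ with $b_i\leq\beta_*(s_i,\gamma_i)$.
Since $\cone$ is open, there is $\bar\beta\in(0,b_2]$ with $A-\bar\beta I\in\cone$.
This is the only place where the construction uses nondegeneracy.
We apply Lemma~\ref{lem:removal}, with $B=\bar\beta I$ and a small $\eta$, in each Whitney cube of $\Omega$.
The resulting cells form generation $0$.
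They have density $\bar\beta$ and finite $s$-content for every $s$.

Generation $k+1$ arises by refining all cells of generation $k$.
For a cell with density in $(b_{i+1},b_i]$ we use Proposition~\ref{prop:cell} with the parameters $(s_i,\gamma_i)$.
The densities in generation $k$ lie between $\bar\beta^{2^k}$ and $4^{-k}\bar\beta$.
So each generation involves only finitely many values of $i$, and it has finite $s$-content for every $s$.

Fix $i$.
From some generation on, only parameters $(s_{i'},\gamma_{i'})$ with $i'\geq i$ are used.
Inequality \eqref{eq:halving} for these parameters implies \eqref{eq:halving} for $(s_i,\gamma_i)$, because $r_j\leq1$ and $\beta_j\leq\beta$ there.
From then on, the sum of $r^{d-s_i}\beta^{\gamma_i}$ over one generation is at least halved in each step.
As $i$ was arbitrary, the sum over all cells of all generations satisfies
\begin{equation}\label{eq:total}
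\sum r^{d-s}\beta^\gamma<\infty\qquad\text{for all }s,\gamma\in(0,1).
\end{equation}

\paragraph{The exact solution.}
Let $\O$ be the union of all solid parts.
The states $A+D^4u_k$ of the successive generations are bounded by $2d+4$.
At almost every point of $\O$ they are eventually constant in $k$ and have trace $1$.
Every other point lies in a cell of each generation, and there the states tend to $0$.
The limit is therefore of the form $A+D^4u$ with $u\in X(\Omega)$, and $(\O,u)$ is a $0$-solution.
In a cell $Q_j$ with state $A_j$, all later modifications add up to an element of $X(Q_j)$.
Hence
\begin{equation}\label{eq:cellvolume}
|\O\cap Q_j|=\int_{Q_j}\tr(A+D^4u)=|Q_j|\tr A_j.
\end{equation}

\paragraph{Designs with cubical cavities.}
Let $\varepsilon<\frac12$ with $\varepsilon^4<\bar\beta$.
We run the same process, but do not refine a cell once its density is at most $\varepsilon^4$.
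The process ends after finitely many generations, and its solid part is contained in $\O$.
The final cells $Q_j$ have densities in $[\varepsilon^8,\varepsilon^4]$, so \eqref{eq:total} gives $\sum_jr_j^{d-s}\leq C(s,\gamma)\,\varepsilon^{-8\gamma}$.
Consequently
\begin{equation}\label{eq:final}
\sum_{r_j<\varepsilon}r_j^d+\varepsilon\sum_{r_j\geq\varepsilon}r_j^{d-1}\leq\varepsilon^s\sum_jr_j^{d-s}\leq C(s,\gamma)\,\varepsilon^{s-8\gamma}.
\end{equation}

In each of the finitely many cells with $r_j\geq\varepsilon$ we open a cavity, namely the concentric closed cube of side $(1-\varepsilon)r_j$.
Let $\psi_j$ be the homogeneous quartic polynomial about the centre of $Q_j$ with $D^4\psi_j=A_j$.
Let $\varphi_j\in C_c^\infty(Q_j)$ equal $1$ on the cavity, with $|D^k\varphi_j|\leq C(\varepsilon r_j)^{-k}$ for $k\leq4$.
We subtract $\varphi_j\psi_j$ from the potential.
The state then vanishes in the cavity.
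Since $|A_j|\leq3N\varepsilon^4$, it remains bounded everywhere by a constant $K\geq2d+4$ that depends only on $d$.

Let $u_\varepsilon$ be the resulting potential, and let $\O_\varepsilon$ be $\Omega$ without the cavities.
In $\O_\varepsilon$ the state has trace $1$, except in the cells with $r_j<\varepsilon$ and in the walls around the cavities.
The walls have total volume at most $d\varepsilon|\Omega|$.
By \eqref{eq:cellvolume}, the part of $\O$ inside the cavities has volume at most $3N\varepsilon^4|\Omega|$.
So \eqref{eq:final} shows that $(\O_\varepsilon,u_\varepsilon)$ is an $\eta_\varepsilon$-solution with
\[
\eta_\varepsilon+|\O_\varepsilon\triangle\O|+\varepsilon\,\per_{\R^d}(\O_\varepsilon)\leq C(s,\gamma)\,\varepsilon^{s-8\gamma}.
\]
As $s$ and $\gamma$ are arbitrary, this is \eqref{eq:rate}.

\paragraph{Degenerate data.}
For part (i), let $A\in\overline\cone$ with $\tr A<1$.
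Apply Lemma~\ref{lem:removal} with $B=0$ and $\eta=\varepsilon^4$ in each Whitney cube of $\Omega$.
Then open cavities as above in finitely many cells, chosen so that the other cells have total volume at most $\varepsilon$.
This gives a $C\varepsilon$-solution.
The proof of Theorem~\ref{thm:inclusion}, and with it the proofs of Theorems~\ref{thm:main} and~\ref{thm:HS}, is complete.\qed

\end{document}
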